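\documentclass[12pt,fleqn]{article}
\usepackage{latexsym,amsmath,amsfonts}
\numberwithin{equation}{section}
\newtheorem{prop}{\sc Proposition}[section]
\newtheorem{lemma}[prop]{\sc Lemma}
\newtheorem{theorem}[prop]{\sc Theorem}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\medskip\noindent{\em #1.}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{On the largest cover times of regular graphs\\ and planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simple random walk on a connected regular graph with $n$ vertices visits
all the vertices in expected time at most
$\bigl(\frac{15}{16}+o(1)\bigr)n^2$. The constant is best possible. This
proves a conjecture of Aldous and Fill; the previous bound was Feige's
$2n^2$. We also prove their companion conjectures on hitting times.
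For planar graphs we find the sharp constants for the hitting time, the
cover-and-return time and the cover time from the best starting point, and
for planar triangulations that for the cover time from the worst one.
The proofs use the Ray--Knight theorem to replace the vertex set by a
bounded number of targets.
\end{abstract}

\section{Introduction}

Throughout, $G=(V,E)$ is a finite, connected, simple graph with $n$
vertices and $m$ edges, and $\E_v$ refers to simple random walk started at
$v$. Write $T_x$ for the time of the first visit to $x$ and
$C=\max_xT_x$ for the {\em cover time}. The {\em cover-and-return time}
$C^+$ is the first time from $C$ on at which the walk is at its starting
point. We also put $H(u,v)=\E_uT_v$ and $\bar H=n^{-2}\sum_{u,v}H(u,v)$.

How large can these quantities be? Aleliunas et al.\ [\ref{AKLLR}] proved
that $\E_vC^+\le 2m(n-1)$, and Feige [\ref{Fu}] showed that the largest
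expected cover time among all graphs is
$\bigl(\frac4{27}+o(1)\bigr)n^3$. In two basic classes the worst case is
quadratic, and the sharp bounds have not been known.

The first class is that of regular graphs. Here Kahn, Linial, Nisan and
Saks [\ref{KLNS}] proved that $\E_vC=O(n^2)$. The bound was lowered to
$3n^2$ by Coppersmith, Feige and Shearer [\ref{CFS}], and to $2n^2$ by
Feige [\ref{Fc}]. Aldous and Fill [\ref{AF}, Open Problem 6.14]
conjectured that one cubic graph, the {\em necklace}, is asymptotically
the worst regular graph for the cover, hitting, commute and relaxation
times. Its expected cover time from the middle is
$\bigl(\frac{15}{16}+o(1)\bigr)n^2$. The part concerning the relaxation
time was recently proved by Abdi and Ghorbani [\ref{AG}]. We prove the
others.

\begin{theorem}\label{regT}
Let $G$ be $d$-regular, $d\ge3$, and put $K=\frac{d}{2(d-1)}n^2$.
As $n\to\infty$, uniformly in $d$,
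\begin{align*}
\max_v\E_vC&\le\bigl(\tfrac54+o(1)\bigr)K, &
\min_v\E_vC&\le\bigl(1+o(1)\bigr)K,\\
\max_v\E_vC^+&\le\bigl(2+o(1)\bigr)K, &
\max_{u,v}H(u,v)&\le\bigl(1+o(1)\bigr)K,
\end{align*}
and $\bar H\le\bigl(\frac14+o(1)\bigr)n^2$. The four displayed bounds are
best possible for each odd $d$, and the last bound is best possible for
$d=3$.
\end{theorem}

Since $K\le\frac34n^2$, the sharp constants over all regular graphs are
$\frac{15}{16}$, $\frac34$, $\frac32$, $\frac34$ and $\frac14$. (The cycle
satisfies these bounds by direct calculation.) Commute times are at most
$\max_v\E_vC^+$, so for them the constant is also $\frac32$.

The second class is that of planar graphs. Jonasson and Schramm
[\ref{JS}] showed that $cn(\log n)^2<\E_vC<6n^2$, where $c>0$ depends on
the maximal degree. Their upper bound comes from the estimate for
$\E_vC^+$ quoted above. The next theorem gives its optimal form.

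\begin{theorem}\label{planT}
If $G$ is planar, then
\begin{align*}
\max_v\E_vC^+&\le\bigl(\tfrac{1681}{728}+o(1)\bigr)n^2, &
\min_v\E_vC&\le\bigl(\tfrac{1681}{1456}+o(1)\bigr)n^2,\\
\max_{u,v}H(u,v)&\le\bigl(\tfrac{123}{67}+o(1)\bigr)n^2.
\end{align*}
If $G$ is a planar triangulation, then
$\max_v\E_vC\le\bigl(\frac{15}{56}+o(1)\bigr)n^2$. These four constants
are best possible. Moreover, $\max_v\E_vC\le\bigl(1.856+o(1)\bigr)n^2$ for
every planar graph.
\end{theorem}

The extremal planar graphs are assembled from paths and {\em tubes}. The
tube on $x_1,\dots,x_n$ joins $x_i$ to $x_j$ when $0<|i-j|\le3$. It is a
triangulation, since each vertex can be drawn in the face spanned by the
preceding three.

We start from an inequality of Feige [\ref{Fc}], which bounds the cover
time by the weight of a spanning tree in the resistance metric. It is not
sharp even for the necklace, because it charges for many short side
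branches that the walk covers for free. The main step, Lemma \ref{finL},
removes this charge on an arbitrary graph. It rests on the fact that planar
Brownian motion does not return to its starting point. What remains is to
bound the resistance between boundedly many vertices. For planar graphs
this comes down to the inequality $28R+13m\le41n$ of Lemma \ref{planL}.

\medskip
One constant is left undetermined. Theorem \ref{planT} places the largest
value of $\E_vC/n^2$ over all planar graphs only between
$\frac{123}{67}=1.835\ldots$ and $1.856$, asymptotically. We conjecture
that it is attained by a tube with a path attached to one end, with the
walk started a little way inside the other end.

\section{Preliminaries}

The standard facts in this section can be found in [\ref{AF}]. Let
$R(u,v)$ be the effective resistance between $u$ and $v$ when all edges
have resistance one. It is a metric, and it is at most the graph distance.
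Put $D(u,v)=H(u,v)-H(v,u)$. By [\ref{CRRST}] and [\ref{CTW}],
\begin{equation}\label{eH}
H(u,v)=mR(u,v)+\tfrac12D(u,v),\qquad D(u,v)+D(v,w)=D(u,w).
\end{equation}
The second identity shows that some vertex $u$ has $D(u,y)\le0$ for all
$y$.

The {\em voltage} of the unit current from $u$ to $w$ is
\[
f(x)=\tfrac12\bigl(R(u,w)+R(x,w)-R(x,u)\bigr).
\]
It satisfies $0=f(w)\le f\le f(u)=R(u,w)$ and $|f(x)-f(y)|\le R(x,y)$.
With $d_x$ the degree of $x$, Tetali's formula [\ref{Tet}] reads
\begin{equation}\label{eTet}
H(u,w)=\sum_xd_xf(x)=2mR(u,w)-\sum_xd_x\bigl(R(u,w)-f(x)\bigr).
\end{equation}
List the vertices as $w=x_1,\dots,x_n=u$ in order of nondecreasing voltage.
The $j$th {\em gap} is $g_j=f(x_{j+1})-f(x_j)$. The $j$th {\em cut} is the
set of edges between $\{x_1,\dots,x_j\}$ and the other vertices, and $c_j$
is its size. Each cut carries total current one, so $g_j\le1/c_j$.

Write ${\cal D}(\psi)=\sum_{xy\in E}(\psi(x)-\psi(y))^2$. For
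$0\le s\le t\le R(u,w)$, the truncation $\psi=\min\{\max\{f,s\},t\}$
satisfies
\begin{equation}\label{eClip}
{\cal D}(\psi)\le\sum_{xy\in E}
\bigl(\psi(x)-\psi(y)\bigr)\bigl(f(x)-f(y)\bigr)=t-s.
\end{equation}
Hence the resistance between the sets $\{f\le s\}$ and $\{f\ge t\}$ is at
least $t-s$.

For $S\subset V$ let $C_S=\max_{x\in S}T_x$, and let $C_S^+$ be the
corresponding return time. Give each pair $\{x,y\}$, adjacent or not, the
weight $R(x,y)$. Let $\Lambda(S)$ be the least weight of a tree whose
vertex set lies between $S$ and $V$. The next lemma is Feige's inequality
[\ref{Fc}]. We include a proof, since we need it for subsets.

\begin{lemma}\label{FeigeL}
For all $u\in V$ and $S\subset V$,
\[
\E_uC_S\le m\Lambda(S\cup\{u\})+\tfrac12\max_yD(u,y),\qquad
\E_uC_S^+\le2m\Lambda(S\cup\{u\}).
\]
\end{lemma}

\pf{Proof} For the second bound, traverse each edge of an optimal tree in
both directions and use (\ref{eH}).

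For the first, we run the walk in stages. Suppose that a stage begins at
$x$, and that the set $S'$ of unvisited vertices of $S$ is nonempty. Take
an optimal tree for $S'\cup\{x\}$, and let $A$ be the set of neighbors of
$x$ in this tree. The stage ends when the walk hits $A$, say at $Y$. For
each $y\in A$ its expected duration is
\[
H(x,y)-\E H(Y,y)=ms+\tfrac12\E D(x,Y),\qquad s=R(x,y)-\E R(Y,y).
\]
In particular, $s$ does not depend on $y\in A$. If $s\le0$, keep the tree.
If $s>0$, delete $x$ and join $Y$ to the other vertices of $A$; this lowers
the expected weight by $|A|s\ge s$. In both cases we have a tree containing
$S'\cup\{Y\}$. Thus $s$ is at most the expected decrease, during the stage,
of the value of $\Lambda$ on the current position and the unvisited part
of $S$. Sum over the first $j$ stages, stopping when $S$ is covered. The
terms involving $D$ telescope by (\ref{eH}). Now let $j\to\infty$. \qed

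To estimate $\Lambda(S)$ for small $S$, we split a connecting tree into
paths with disjoint neighborhoods.

\begin{lemma}\label{skelL}
Let $|S|\le k$, and let $r,l$ be positive integers. There is a subtree of
$G$ consisting of at most $2k+n/l$ paths $P_i$, each with at most $l$
edges, such that the paths meet only at their ends and every vertex of $S$
is an end. (If $|S|=1$, the tree is a point.) There are also disjoint sets
$U_i\subset V$ with the following properties.
\begin{enumerate}
\item[(i)] $U_i$ lies within distance $r$ of $P_i$, and is empty or induces
a connected subgraph $G[U_i]$.
\item[(ii)] The resistance $R_i$ between the ends of $P_i$ is at most
$4r+2$ plus the largest resistance within $G[U_i]$.
\item[(iii)] In total, at most $n/r$ vertices lie in some $U_i$ and have a
neighbor outside that $U_i$.
\end{enumerate}
In particular, $\Lambda(S)\le\sum_iR_i$.
\end{lemma}

\pf{Proof} Take a subtree containing $S$ with the fewest edges. Cutting it
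at $S$ and at its branch points gives at most $2k$ paths. Cut these further
into pieces of length at most $l$. If $P_i$ has fewer than $4r+2$ edges,
put $U_i=\emptyset$. Otherwise remove $2r+1$ edges from each end of $P_i$,
leaving a path $P_i'$.

The paths $P_i'$ are at mutual distance more than $2r$. Indeed, suppose
that $x\in P_i'$ and $y\in P_j'$, $i\ne j$, are joined by a path of length
at most $2r$. Add this path to the tree, and delete the part of $P_i$ that
runs from $x$ in the direction of $y$. We get a connected subgraph which
contains $S$ and has fewer edges, a contradiction.

Let $N_i(t)$ be the $t$-neighborhood of $P_i'$. The sets $N_i(r)$ are
disjoint. Choose $t\in\{1,\dots,r\}$ with
$|N_i(t)\setminus N_i(t-1)|\le|N_i(r)|/r$, and put $U_i=N_i(t)$. Then (i)
and (iii) are clear, and (ii) follows from Rayleigh monotonicity. \qed

\section{Proof of Theorem \ref{regT}}

We first check sharpness. Suppose that the degrees are bounded, that all
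but $O(1)$ of them are equal, and that the vertices can be numbered so that
\begin{equation}\label{ePipe}
R(x_i,x_j)=\rho|i-j|+O(1).
\end{equation}
Put $K=m\rho n$. By (\ref{eTet}), $H(x_i,x_j)=K(j^2-i^2)/n^2+O(n)$ for
$i<j$, and symmetrically in the other direction. Thus the hitting times
between the two ends are asymptotic to $K$. It follows that
$\max_v\E_vC^+\ge(2-o(1))K$. Since every covering walk travels from one end
to the other, also $\min_v\E_vC\ge(1-o(1))K$. From a middle vertex $v$,
\[
\E_vC\ge H(v,x_1)+\PP_v(T_{x_1}<T_{x_n})H(x_1,x_n)
=\bigl(\tfrac34+\tfrac12+o(1)\bigr)K.
\]
Finally, (\ref{eH}) gives $\bar H\sim K/3$.

The necklace of degree $d$ is a row of copies of $K_{d+1}$ with one edge
removed, joined by bridges between the vertices of degree $d-1$. For odd
$d$ and large even $n$, two caps of bounded size make it regular with $n$
vertices. A bead and a bridge have $d+1$ vertices and resistance
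$1+2/(d-1)$. So (\ref{ePipe}) holds with $\rho=1/(d-1)$, as required.

The upper bounds follow from three lemmas. The first is the main one.

\begin{lemma}\label{finL}
For every $\eps>0$ there is a $k$ such that every connected graph has a set
$S$ of at most $k$ vertices satisfying, for all $u$,
\[
\E_uC\le\E_uC_S+\eps m\Lambda(V),\qquad
\E_uC^+\le\E_uC_S^++\eps m\Lambda(V).
\]
\end{lemma}

\begin{lemma}\label{voltL}
Let $d\ge3$, and let $h_d=\sum_{j\le d}1/j$.
\begin{enumerate}
\item[(a)] If all degrees are at least $d$, the ordered voltages of any
unit current satisfy $f(x_i)\le\frac{i}{d-1}+\frac{2h_d}{d+1}$.
\item[(b)] If all but $b$ vertices have degree at least $d$, then all
resistances are at most $\frac n{d-1}+(d+1)(b+1)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{steinL}
Suppose that all degrees are at least $d\ge3$, and put $L=n/(d-1)$. Then
$\Lambda(V)\le3L$. For fixed $k$ and $|S|\le k$ we have
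$\Lambda(S)\le(1+o(1))L$, uniformly in $d$. If $d$ is fixed, then also
$n^{-2}\sum_{x,y}R(x,y)\le\bigl(\frac13+o(1)\bigr)L$.
\end{lemma}

\pf{Proof of Theorem \ref{regT} from Lemmas \ref{finL}--\ref{steinL}}
Note that $K=mL$. Lemmas \ref{FeigeL}, \ref{finL} and \ref{steinL} give
\begin{equation}\label{eMain}
\E_uC\le mL+\tfrac12\max_yD(u,y)+o(mL),\qquad
\E_uC^+\le\bigl(2+o(1)\bigr)mL.
\end{equation}
This proves the bound on $C^+$. Choosing $u$ with $\max_yD(u,y)=0$ proves
the bound on $\min_v\E_vC$.

Fix $u,w$ and write $R=R(u,w)$. The error term in Lemma \ref{voltL}(a) is
$O(L\log n/n)$. Hence $R\le(1+o(1))L$, and
\[
\sum_i\bigl(R-f(x_i)\bigr)\ge\tfrac12(d-1)R^2-o(nL).
\]
Put $m_0=nd/2$. By (\ref{eTet}),
\begin{equation}\label{eHit}
H(u,w)\le2mR-m_0R^2/L+o(mL).
\end{equation}
As $m=m_0$, this is at most $(1+o(1))K$. By (\ref{eH}) it also gives
\[
\tfrac12D(u,w)\le mR(1-R/L)+o(K)\le\bigl(\tfrac14+o(1)\bigr)K.
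\]
Inserting this in (\ref{eMain}) proves the bound on $\max_v\E_vC$.

It remains to treat $\bar H=mn^{-2}\sum_{x,y}R(x,y)$. For fixed $d$, Lemma
\ref{steinL} gives $\bar H\le(\frac13+o(1))K\le(\frac14+o(1))n^2$. For
large $d$, choose $k$ independent uniform vertices and an optimal tree
containing them. Each edge of the tree separates at most $k^2/2$ of the
$k(k-1)$ ordered pairs. Therefore $\bar H\le\frac{k}{2(k-1)}(1+o(1))K$,
uniformly in $d$. When $k$ and $d$ are large, the coefficient of $n^2$ here
is arbitrarily close to $\frac14$. \qed

\noindent{\bf Remark.} Only the lower bound on the degrees was used in
(\ref{eMain}) and (\ref{eHit}). If the average degree $\bar d$ is at least
$2d$, they give $\E_vC\le(1+o(1))\frac{\bar d-d/2}{d-1}n^2$. For fixed $d$
and $\bar d=o(n)$, a necklace with a clique at one end attains this. It is
the sharp form, in that range, of the bound $O(mn/d)$ of [\ref{KLNS}].

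\pf{Proof of Lemma \ref{finL}}
We let the walk run in continuous time, with holding times of mean one.
This does not change the expectations in the lemma. The {\em local time} at
$x$ is the time spent at $x$ divided by $d_x$.

Start the walk at $b$, and let $\Gamma_b(U)$ be the local time accumulated
at $b$ before $U$ is covered. The occupation identity [\ref{AF}, Chapter 2]
gives $\E_bC_U^+=2m\,\E\Gamma_b(U)$. Let $\lambda>0$ be any upper bound for
$\Lambda(U\cup\{b\})$. Then
\begin{equation}\label{eTail}
\E\Gamma_b(U)\le\lambda,\qquad
\PP\bigl(\Gamma_b(U)>t\bigr)\le3e^{-t/(3\lambda)}.
\end{equation}
The first bound follows from Lemma \ref{FeigeL}. The second follows from
Markov's inequality, applied afresh after each $3\lambda$ units of local
time.

The {\em length} of a sequence of vertices is the sum of the resistances
between consecutive terms. Consider a sequence of length at most $h$, which
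we call a {\em block}, divided into at most $N$ consecutive {\em pieces} of
length at most $h/N$ each. List the first and last terms of the pieces, in
order, as $z_0,\dots,z_q$. The {\em excess} of the block is
\[
\sum_{j<q}R(z_j,z_{j+1})-R(z_0,z_q).
\]

\medskip\noindent{\bf Claim.} {\em For every $\eps>0$ there are $N$ and
$\theta>0$ with the following property. Suppose that the excess is at most
$\theta h$. Let $U$ be the set of vertices of the block that are missed by
a walk from $z_0$ to $b=z_q$. Then $\E\Gamma_b(U)\le\eps h$, where
$\Gamma_b$ refers to an independent walk.}

\medskip
To prove this, measure resistances and local times in units of $h$. Put
$s_j=\sum_{j\le i<q}R(z_i,z_{i+1})\le1$. For $i<j$ the triangle inequality
gives
\begin{equation}\label{eFlat}
s_i-s_j-\theta\le R(z_i,z_j)\le s_i-s_j.
\end{equation}
Fix a small $\eta>0$, and take $N\ge1/\eta$. Call a piece {\em near} if its
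last term $z_j$ has $s_j<\eta$, and {\em far} otherwise.

All vertices of near pieces are within resistance $2\eta$ of $b$. Divide
the block into at most $2/\eta$ runs of length at most $\eta$. A run $Z$
which meets a near piece has $\Lambda(Z\cup\{b\})\le3\eta$. By
(\ref{eTail}) and a union bound, the expected local time at $b$ needed to
cover all near pieces is $O(\eta\log(1/\eta))$. Choose $\eta$ to make this
at most $\eps/2$. Covering the whole block takes expected local time at
most $1$. So it suffices to show that, with probability at least
$1-\eps/2$, all far pieces are covered by time $T_b$.

Let $\ell_j$ be the local time at $z_j$ at time $T_b$. By (\ref{eTail}),
applied to each piece from its last term, the probability that some far
piece is not covered is at most
\begin{equation}\label{eFar}
\PP\Bigl(\min_{j:\,s_j\ge\eta}\ell_j\le N^{-1/2}\Bigr)+3Ne^{-\sqrt N/3}.
\end{equation}
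The Green function of the walk killed at $b$ is
\[
\gamma(z_i,z_j)=\tfrac12\bigl(R(z_i,b)+R(z_j,b)-R(z_i,z_j)\bigr).
\]
By (\ref{eFlat}), it is within $\theta$ of $\min\{s_i,s_j\}$. Kac's moment
formula [\ref{MR}] states that
\[
\E\,\ell_{j_1}\cdots\ell_{j_p}=\sum_\pi\gamma(z_0,z_{j_{\pi1}})
\gamma(z_{j_{\pi1}},z_{j_{\pi2}})\cdots\gamma(z_{j_{\pi(p-1)}},z_{j_{\pi p}}),
\]
the sum being over permutations. These moments are at most $p!$, so the
method of moments applies.

Fix $N$ and take any sequence of blocks with $\theta\to0$. Along a
subsequence, $q$ and the set $\{j:s_j\ge\eta\}$ are constant and the $s_j$
converge. Then $(\ell_j)$ converges in law to the local times at the points
$s_j$ of linear Brownian motion started at $s_0$ and killed at $0$,
normalized to have Green function $\min\{s,s'\}$. By the first Ray--Knight
theorem [\ref{MR}], these local times have the law of
$(\frac12|B_{s_j}|^2)_j$, where $B$ is planar Brownian motion started at
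the origin. Consequently, as $\theta\to0$, the upper limit of the first
term in (\ref{eFar}), taken over all graphs and blocks, is at most
\[
\PP\Bigl(\min_{\eta\le s\le1}\tfrac12|B_s|^2\le N^{-1/2}\Bigr).
\]
This tends to $0$ as $N\to\infty$, because $B$ does not return to the
origin. Choosing first $N$ and then $\theta$ proves the claim.

\medskip
Next we find a scale at which most blocks have small excess. The argument
is a discrete form of the differentiability of Lipschitz curves in metric
spaces; compare [\ref{Ki}]. Put $W=\Lambda(V)$. A tour around an optimal
tree is a sequence $y_0,y_1,\dots$ of length $2W$ containing every vertex.
Let $t_j$ be the length of $y_0,\dots,y_j$, and let $h_p=3WN^{-p}$. The
blocks of level $p$ are the nonempty sequences
$(y_j:ih_p\le t_j<(i+1)h_p)$. There are at most $N^p$ of them, and their
pieces are the blocks of level $p+1$.

Let $\lambda_p$ be the length of the subsequence formed by the first and
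last terms of the blocks of level $p$. Then $0\le\lambda_p\le2W$, and
$\lambda_{p+1}-\lambda_p$ is the total excess of these blocks. Hence some
$p\le1/(\eps\theta)$ has $\lambda_{p+1}-\lambda_p\le2\eps\theta W$. At this
level, at most $2\eps W/h_p$ blocks have excess greater than $\theta h_p$.
Let $S$ be the set of first and last terms of all blocks of level $p$. Then
$|S|\le2N^{1/(\eps\theta)}$.

Run a walk from $u$. For each block, consider the first time at which both
of its ends have been visited. The walk has then just travelled from one
end to the other. At this time insert an independent loop, which covers the
vertices of the block missed during that journey and then returns. By the
strong Markov property, the walk with all the loops inserted is again a
simple random walk. It has covered $V$ once the original walk has covered
$S$ and the loops are complete.

Apply the claim, in whichever direction the block was traversed, to the
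blocks of small excess, and apply (\ref{eTail}) to the others. The expected
total duration of the loops is at most
\[
2m\bigl(N^p\eps h_p+2\eps W\bigr)=10\eps mW.
\]
Both inequalities follow, with $10\eps$ in place of $\eps$. \qed

\pf{Proof of Lemma \ref{voltL}}
Ordering the vertices and estimating resistances across the resulting cuts
is also the approach of [\ref{AG}]. We claim no priority for the resulting
bound on commute times.

If $c_j\ge d-1$, then $g_j\le1/(d-1)$. Suppose instead that
$c=c_j\le d-2$, that $j+d<n$, and that the vertices of
$I=\{x_{j+1},\dots,x_{j+d}\}$ have degree at least $d$. We show that
\begin{equation}\label{eWin}
g_j+\dots+g_{j+d}\le\frac{d+1}{d-1}.
\end{equation}
Let $A$ and $B$ be the sets of vertices before and after $I$. By
(\ref{eClip}), it is enough to construct a unit flow from $A$ to $B$ with
energy at most $(d+1)/(d-1)$. If an edge joins $A$ to $B$, use that edge.

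Otherwise, let $X\subset I$ consist of the vertices adjacent to $A$, and
let $a_x$ be the number of edges from $x\in X$ to $A$. Then
$\sum_xa_x=c$. Each $x\in X$ has at least $d-a_x-(|X|-1)\ge d-c$ neighbors
outside $A\cup X$. Each $y\in I\setminus X$ has a neighbor in $B$, because
$|I|=d$. Send $1/c$ along every edge leaving $A$. At each $x\in X$, divide
the flow equally among $d-c$ neighbors outside $A\cup X$. From each
$y\in I\setminus X$, send what arrives along one edge to $B$; this amount
is at most $1/(d-c)$. The three steps have total energy at most
\[
\frac1c+\frac2{d-c}.
\]
This expression is convex in $c$, and it is at most $1+2/(d-1)$ at $c=1$
and at $c=d-2$. So (\ref{eWin}) holds.

For (b), pass through the gaps in order. Take a single gap when
$c_j\ge d-1$, and otherwise take $d+1$ gaps by (\ref{eWin}). If neither is
possible, use $g_j\le1$. This happens at most $(d+1)(b+1)$ times.

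For (a), note that a set of $s\le d$ vertices has at least
$s(d+1-s)\ge d$ boundary edges. Hence
\[
g_1+\dots+g_d\le\sum_{s=1}^d\frac1{s(d+1-s)}=\frac{2h_d}{d+1}.
\]
For the same reason, $c_j\le d-2$ implies $j+d<n$. So from $j=d+1$ on, one
of the two steps above is always possible. To reach $x_i$ we use at most
$i-1$ further gaps, since the last group overshoots by at most $d$. \qed

\pf{Proof of Lemma \ref{steinL}}
We first use the excess resistances of [\ref{CFS}]. Put $a_x=1/(d_x+1)$.
For an edge $xy$, the function equal to $a_x$ at $x$, to $-a_y$ at $y$ and
to zero elsewhere has energy at most $a_x+a_y$. Thus $R(x,y)\ge a_x+a_y$.
By Foster's identity $\sum_{xy\in E}R(x,y)=n-1$,
\[
\sum_{xy\in E}\bigl(R(x,y)-a_x-a_y\bigr)=\sum_xa_x-1\le\frac n{d+1}.
\]
A subtree of $G$ with $t$ edges therefore has weight at most
$(n+2t)/(d+1)$. In particular, $\Lambda(V)\le3L$.

Starting from any vertex, repeatedly select a vertex at distance exactly
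$3$ from the set already selected. The selected vertices have disjoint
closed neighborhoods, so there are at most $n/(d+1)$ of them. At the end,
every vertex is within distance $2$ of one of them. Hence $S$ lies in a
subtree with at most $3n/(d+1)+2k$ edges, and
\[
\Lambda(S)\le\Bigl(1+\frac6{d+1}+\frac{4k}n\Bigr)L.
\]
This deals with large $d$, so we may now take $d$ to be fixed.

Apply Lemma \ref{skelL} with $l=\lfloor\eps n\rfloor$ and a fixed
$r\ge2(d+1)/\eps$, and apply Lemma \ref{voltL}(b) to each $G[U_i]$. For
large $n$ we get
\begin{equation}\label{eLoc}
\sum_i\Bigl(R_i-\frac{|U_i|}{d-1}\Bigr)_+\le\frac{(d+1)n}r+O(1)\le\eps n.
\end{equation}
Thus $\Lambda(S)\le L+\eps n$, which proves the second assertion.

For the third, let $S$ be a maximal set with mutual graph distances greater
than $\eps n$. Then $|S|\le2/\eps$. Regard the paths $P_i$ as the edges of
a tree, with weights $R_i$. Assign the vertices of $U_i$ to an end of
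$P_i$, and every other vertex to a nearest point of $S$. No vertex moves
farther than $2\eps n$. Let $p_i\le\frac12$ be the proportion of vertices
assigned to the lighter side of $P_i$. Then
\[
n^{-2}\sum_{x,y}R(x,y)\le4\eps n+\sum_i2p_i(1-p_i)R_i
=4\eps n+\int_0^{1/2}(2-4t)\sum_{i:\,p_i\ge t}R_i\,dt.
\]
For $t>0$ the edges with $p_i\ge t$, if there are any, form a subtree.
Choose two of its leaves. At least $tn$ vertices are assigned to or beyond
each of them. These vertices belong to no $U_i$ with $p_i\ge t$, except
possibly for the edges at the two leaves, and those edges have
$R_i\le\eps n$. By (\ref{eLoc}), the inner sum is at most
$(1-2t)L+3\eps n$. The integral is therefore at most $L/3+O(\eps n)$. \qed

\section{Proof of Theorem \ref{planT}}

In place of Lemma \ref{voltL} we use the following inequality.

\begin{lemma}\label{planL}
In every connected planar graph, $28R(a,b)+13m\le41n$ for all vertices
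$a,b$.
\end{lemma}

\pf{Proof of Theorem \ref{planT} from Lemma \ref{planL}}
Write $m=(1+2x)n$, so that $-\frac1{2n}\le x\le1$, and put
\[
L=\frac{41n-13m}{28}=\Bigl(1-\frac{13}{14}x\Bigr)n,\qquad
A=\frac{3n-m}2=(1-x)n.
\]

We begin with the examples. In the tube, (\ref{ePipe}) holds with
$\rho=1/14$. The upper bound is Lemma \ref{planL}, applied to the tube on
$x_i,\dots,x_j$. For the lower bound, test with a truncated linear function
of the index and note that $1+4+9=14$. So the middle of the tube has
$\E_vC\ge(\frac54\cdot\frac3{14}-o(1))n^2=(\frac{15}{56}-o(1))n^2$.

Now take a tube with $xn$ vertices, and use the other vertices to attach
paths of equal length to its two ends. The extreme vertices are at
resistance $L+O(1)$, and both hitting times between them are $mL+O(n)$.
Hence $\min_v\E_vC\ge mL-O(n)$ and $\max_v\E_vC^+\ge2mL-O(n)$. The maximum
of $mL$ is $\frac{1681}{1456}n^2$, attained at $x=\frac{15}{52}$. If
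instead we attach a single path, then by (\ref{eTet}) the hitting time from
the free end of the tube to the free end of the path is asymptotic to
\begin{equation}\label{ePH}
\Bigl(\frac3{14}x^2+6x(1-x)+(1-x)^2\Bigr)n^2
=\Bigl(1+4x-\frac{67}{14}x^2\Bigr)n^2.
\end{equation}
Its maximum is $\frac{123}{67}n^2$, attained at $x=\frac{28}{67}$.

For the upper bounds, let $|S|\le k$ and apply Lemma \ref{skelL} with
$l=n$. Write $e(U)$ for the number of edges inside $U$, and $n_0$ for the
number of vertices in no $U_i$. An edge that is inside no $U_i$ has both
ends among these $n_0$ vertices and those counted in (iii). By planarity,
$\sum_ie(U_i)\ge m-3(n_0+n/r)$. Applying Lemma \ref{planL} to each $G[U_i]$
gives
\[
28\Lambda(S)\le41(n-n_0)-13m+39(n_0+n/r)+O(kr).
\]
Since $r$ is arbitrary, $\Lambda(S)\le L+o(n)$. Also $\Lambda(V)\le n$. By
Lemmas \ref{FeigeL} and \ref{finL}, the inequalities (\ref{eMain}) hold
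with the present $L$. This proves the bounds on $\max_v\E_vC^+$ and
$\min_v\E_vC$.

Next let $f$ be the voltage from $u$ to $w$, and put $R=R(u,w)\le L$. For
$0\le t<R$ let $P=\{f\le t\}$, and let $c(t)$ be the number of edges
leaving $P$. By the maximum principle, $P$ and its complement are both
connected. Contract the complement to one vertex and remove duplicate
edges. By (\ref{eClip}), this vertex is at resistance at least $t$ from
$w$. Lemma \ref{planL} and planarity give
\[
28t+13e(P)\le41(|P|+1),\qquad m-e(P)-c(t)\le3(n-|P|).
\]
Eliminating $|P|$, we find that $2e(P)\ge84t-82A-41c(t)-123$. Since $f$
changes by at most one along an edge, also $e(P)\ge t-1$. Therefore
\[
\sum_{y\in P}d_y\ge2t+82(t-A)_+-41c(t)-123.
\]
Integrate over $t$, using
$\int_0^Rc(t)\,dt=\sum_{yz\in E}|f(y)-f(z)|\le m$. By (\ref{eTet}),
\begin{equation}\label{ePlanH}
H(u,w)\le2mR-R^2-41(R-A)_+^2+O(n).
\end{equation}
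We may assume $x\ge0$, at the cost of changing the error term. The right
side is concave in $R$ with its maximum at $R=L$, where it equals
(\ref{ePH}) up to $O(n)$. This proves the bound on $H$.

Finally, (\ref{eH}) and (\ref{ePlanH}) give
\[
\tfrac12D(u,w)\le mR-R^2-41(R-A)_+^2+O(n).
\]
If $x\le\frac14$, this is at most $m^2/4+O(n)$, and (\ref{eMain}) yields
$\E_uC\le(1.72+o(1))n^2$. If $x\ge\frac14$, it is at most
$A(m-A)+(m-2A)^2/168+O(n)$, and (\ref{eMain}) yields
\[
\E_uC\le\Bigl(\frac{169+676x-800x^2}{168}+o(1)\Bigr)n^2.
\]
The fraction is always less than $1.856$. For triangulations $x\to1$, and
it tends to $\frac{15}{56}$. \qed

\pf{Proof of Lemma \ref{planL}}
Suppose that the lemma fails. Among the counterexamples with the fewest
vertices, choose $G,a,b$ to maximize $28R(a,b)+13m$. Then $a\ne b$, since
$m\le3n$. Let $f$ be the voltage from $a$ to $b$, and put
$i_{xy}=|f(x)-f(y)|\le R(x,y)$. Writing $i=i_{xy}$, the rank-one update
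formula for the Laplacian gives the following three facts.
\begin{itemize}
\item Identifying $x$ and $y$ lowers $R(a,b)$ by $i^2/R(x,y)\le i$.
\item Deleting an edge $xy$ which is not a bridge raises $R(a,b)$ by
$i^2/(1-R(x,y))\ge i^2/(1-i)$.
\item Adding an edge $xy$ lowers $R(a,b)$ by $i^2/(1+R(x,y))\le i^2/(1+i)$.
\end{itemize}

Suppose that an edge $xy$ lies in $t\le1$ triangles. Contract it and remove
duplicate edges. The new graph has $n-1$ vertices and $m-1-t$ edges, and it
satisfies the lemma. As $G$ does not, $28i_{xy}>28-13t$. This is impossible
for $t=0$. For $t=1$ it gives $i_{xy}>15/28$, and then deleting the edge
raises $28R(a,b)$ by more than $13$, contrary to maximality. So every edge
lies in at least two triangles. In particular, $n\ge4$, and
$i_{xy}\le R(x,y)\le\frac12$ on every edge.

Since $28\cdot0.81/1.9<13$, maximality also implies:
\begin{equation}\label{eAdd}
\hbox{no new edge $xy$ with $i_{xy}\le9/10$ can be added keeping $G$ planar.}
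\end{equation}

\medskip\noindent{\bf Case 1:} $G$ has a cut vertex $x$.
Then $x$ has at least three neighbors in each component of $G-x$. The
currents into and out of $x$ each total at most one, so some neighbor $y$
has $i_{xy}\le\frac13$. Let $z$ be a neighbor of $x$ in another component.
We can draw $G$ with $xy$ and $xz$ consecutive around $x$, so the edge $yz$
can be added. But $i_{yz}\le\frac56$, contradicting (\ref{eAdd}).

\medskip\noindent{\bf Case 2:} $G$ is $2$-connected, and some face is
bounded by a cycle of length at least four.
Let $x$ maximize $f$ on this cycle, and let $y,z$ be its neighbors on the
cycle, with $f(y)\ge f(z)$. Since $i_{yz}\le\frac12$, (\ref{eAdd}) shows
that $yz$ is already an edge. Let $y'\ne x$ be the other neighbor of $y$ on
the cycle. Then $xy'$ is not an edge, because it would cross $yz$.

The edge $xy$ lies in a triangle $xyw$ with $w\ne z$. Truncate $f$ to
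$[f(y),f(x)]$. The edges $xy$, $xz$, $xw$ and $wy$ contribute at least
$\frac52i_{xy}^2$ to the energy. By (\ref{eClip}), $i_{xy}\le\frac25$. Thus
$i_{xy'}\le\frac25+\frac12$, which again contradicts (\ref{eAdd}).

\medskip\noindent{\bf Case 3:} $G$ is a triangulation.
The gaps with index outside $[3,n-3]$ total at most $4\cdot\frac12=2$.
Reset them to zero, and let $\Delta$ be the sum of the remaining gaps. For
$j,k\in[3,n-3]$ let $N_{jk}$ be the number of edges lying in both the $j$th
and the $k$th cut. Any $s\ge3$ vertices span at most $3s-6$ edges, so
\begin{align*}
N_{jj}&\ge(3n-6)-(3j-6)-\bigl(3(n-j)-6\bigr)=6,\\
N_{j,j+1}&\ge(3n-6)-\bigl(3(j+1)-6\bigr)-\bigl(3(n-j)-6\bigr)=3.
\end{align*}
Also $N_{j,j+2}\ge1$, since $G$ is $3$-connected. The gaps are nonnegative,
so (\ref{eClip}) and the Cauchy--Schwarz inequality give
\begin{align*}
\Delta\ge\sum_{j,k}N_{jk}g_jg_k
&\ge\sum_j\Bigl(g_j^2+(g_j+g_{j+1})^2+(g_j+g_{j+1}+g_{j+2})^2\Bigr)\\
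&\ge\frac{14\Delta^2}n.
\end{align*}
Hence $R(a,b)\le n/14+2$, and $28R(a,b)+13m\le41n-22$. So $G$ is not a
counterexample. \qed

\begin{center}
{\sc References}
\end{center}

\begin{enumerate}
\item {\sc M. Abdi and E. Ghorbani}, Graphs with minimum algebraic
connectivity I: Proofs of Aldous--Fill and Guiduli--Mohar conjectures,
arXiv:2609.26699 (2026). \label{AG}
\item {\sc D. Aldous and J. A. Fill}, ``Reversible Markov Chains and Random
Walks on Graphs,'' unfinished monograph, 2002, recompiled 2014. \label{AF}
\item {\sc R. Aleliunas, R. M. Karp, R. J. Lipton, L. Lov\'asz and
C. Rackoff}, Random walks, universal traversal sequences, and the
complexity of maze problems, {\em Proc.\ 20th Ann.\ Symp.\ Found.\ of
Comp.\ Sci.}, IEEE (1979), 218--223. \label{AKLLR}
\item {\sc A. K. Chandra, P. Raghavan, W. L. Ruzzo, R. Smolensky and
P. Tiwari}, The electrical resistance of a graph captures its commute and
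cover times, {\em Comput.\ Complexity} {\bf 6} (1996/97), 312--340.
\label{CRRST}
\item {\sc D. Coppersmith, U. Feige and J. Shearer}, Random walks on
regular and irregular graphs, {\em SIAM J.\ Discrete Math.} {\bf 9} (1996),
301--308. \label{CFS}
\item {\sc D. Coppersmith, P. Tetali and P. Winkler}, Collisions among
random walks on a graph, {\em SIAM J.\ Discrete Math.} {\bf 6} (1993),
363--374. \label{CTW}
\item {\sc U. Feige}, A tight upper bound on the cover time for random
walks on graphs, {\em Random Struct.\ Alg.} {\bf 6} (1995), 51--54.
\label{Fu}
\item {\sc U. Feige}, Collecting coupons on trees, and the cover time of
random walks, {\em Comput.\ Complexity} {\bf 6} (1996/97), 341--356.
\label{Fc}
\item {\sc J. Jonasson and O. Schramm}, On the cover time of planar graphs,
{\em Electron.\ Comm.\ Probab.} {\bf 5} (2000), 85--90. \label{JS}
\item {\sc J. D. Kahn, N. Linial, N. Nisan and M. E. Saks}, On the cover
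time of random walks on graphs, {\em J.\ Theoret.\ Probab.} {\bf 2} (1989),
121--128. \label{KLNS}
\item {\sc B. Kirchheim}, Rectifiable metric spaces: local structure and
regularity of the Hausdorff measure, {\em Proc.\ Amer.\ Math.\ Soc.}
{\bf 121} (1994), 113--123. \label{Ki}
\item {\sc M. B. Marcus and J. Rosen}, ``Markov Processes, Gaussian
Processes, and Local Times,'' Cambridge University Press, 2006. \label{MR}
\item {\sc P. Tetali}, Random walks and the effective resistance of
networks, {\em J.\ Theoret.\ Probab.} {\bf 4} (1991), 101--109. \label{Tet}
\end{enumerate}

\end{document}
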